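\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,bm,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\bm{X}}
\newcommand{\Y}{\bm{Y}}
\newcommand{\Z}{\bm{Z}}
\newcommand{\Xin}{\bm{X}^{\rm in}}
\newcommand{\bu}{\bm{u}}
\newcommand{\bv}{\bm{v}}
\newcommand{\bw}{\bm{w}}
\newcommand{\bx}{\bm{x}}
\newcommand{\bz}{\bm{z}}
\newcommand{\ff}{\bm{f}}
\newcommand{\FF}{\bm{F}}
\newcommand{\bphi}{\bm{\phi}}
\newcommand{\p}{\partial}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
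\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\allowdisplaybreaks

\begin{document}
\title{Global dynamics of the slender body free boundary problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the slender body free boundary problem, in which a closed, inextensible elastic filament of radius $\epsilon$ moves through a 3D Stokes fluid. Ohm proved local well-posedness for small $\epsilon$ and data in $h^{4,\alpha}$. We show that for a thin filament with data in $H^\gamma$, $\gamma>5/2$, the solution persists as long as the centerline stays away from self-intersection. If the bending energy is below that of the figure-eight elastica, the solution is global and converges exponentially to a circle. We also prove local well-posedness and analyticity for every radius below the reach of the centerline, and we derive resistive force theory in the limit $\epsilon\to0$. Unconditional global existence is false and the exponent $5/2$ is sharp: for every radius, there are smooth data arbitrarily close to a circle in $H^{5/2}$ whose solutions break down in finite time.
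\end{abstract}

\maketitle
\tableofcontents
\setlength{\parskip}{4pt}

\section{Introduction}
We study the long-time motion of a closed elastic filament of unit length and radius $\epsilon$ in a Stokes fluid. Its centerline is $\X(\cdot,t):\T\to\R^3$, where $\T=\R/\mathbb Z$, and the fluid fills
\[
\Omega_{\X}=\{\bx\in\R^3:\dist(\bx,\X(\T))>\epsilon\}.
\]
The \emph{slender body free boundary problem} of Ohm \cite{O2} reads
\begin{equation}\label{eq:FBP}
\begin{aligned}
-\Delta\bu+\nabla p=0,\quad \dv\bu&=0 &&\text{in }\Omega_{\X},\\
\int_0^{2\pi}(\bm\sigma[\bu]\bm n)\,\mc J_\epsilon\,d\theta&=-\X_{ssss}+(\tau\X_s)_s &&\text{for }s\in\T,\\
\bu&=\X_t(s,t) &&\text{on cross section $s$ of }\p\Omega_{\X},
\end{aligned}
\end{equation}
with $\bu\to0$ at infinity. Here $\bm\sigma[\bu]=\nabla\bu+\nabla\bu^{\rm T}-p{\bf I}$, the normal $\bm n$ points into the filament, and $\mc J_\epsilon\,d\theta\,ds$ is the surface element. The tension $\tau$ keeps the curve \emph{inextensible}, meaning $\abs{\X_s}=1$. In terms of the slender body Neumann-to-Dirichlet (NtD) map $\mc L_\epsilon$ of \cite{MOS}, the problem is the curve evolution
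\begin{equation}\label{eq:evol}
\X_t=\mc L_\epsilon(\X)\ff,\qquad \ff=-\X_{ssss}+(\tau\X_s)_s,\qquad\abs{\X_s}=1.
\end{equation}

The cross sections must be disjoint for \eqref{eq:FBP} to make sense. Let $\rho(\X)$ be the \emph{reach} of the centerline, the largest $r$ such that each point at distance less than $r$ has a unique nearest point on the curve. We call $\X$ \emph{admissible} if it is a $C^2$ embedding with $\rho(\X)>\epsilon$. For a curve of unit length this forces $\epsilon<1/(2\pi)$. We write
\[
E(\X)=\frac12\int_\T\abs{\X_{ss}}^2\,ds,\qquad
\abs{\X}_\star=\inf_{s\ne s'}\frac{\abs{\X(s)-\X(s')}}{\abs{s-s'}},\qquad L=\abs{\log\epsilon},
\]
where $\abs{s-s'}$ is the distance in $\T$. The norm of $H^\ell(\T)$ is $\norm{\cdot}_\ell$, and $\norm{\cdot}=\norm{\cdot}_0$. An \emph{elastica} is an inextensible closed curve with $\ff=0$ for some $\tau$. Circles, always traversed once, are the elasticae of least energy $2\pi^2$. The figure-eight elastica has energy $E_8\approx56.22$.

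By \cite[Theorem 1.1]{O2}, if $\Xin\in h^{4,\alpha}$, $\norm{\Xin}_{C^{4,\alpha}}<M$, $\abs{\Xin}_\star>m$ and $\epsilon<\epsilon_0(M,m)$, then \eqref{eq:evol} has a unique solution for a short time depending on $\epsilon$. Global existence and convergence to equilibrium are recorded as open in \cite{O3}. Our main result addresses both questions. Throughout, we fix $\gamma\in(\frac52,\frac72)$; smoother data are covered by embedding. Solutions are defined in section \ref{subsec:sol}, and $T_*$ is the maximal time of existence.

\begin{theorem}[Global well-posedness]\label{thm:global}
Let $\Xin$ be inextensible with $\norm{\Xin}_\gamma\le M$.
\begin{enumerate}
\item[(i)] For each $m>0$ there is $\epsilon_0(\gamma,M,m)>0$ with the following property. If $\abs{\Xin}_\star>m$ and $\epsilon<\epsilon_0$, then \eqref{eq:evol} has a unique maximal solution, and either $T_*=\infty$ or $\abs{\X(t)}_\star=m$ at some $t<T_*$. Up to the first such time, $\rho(\X(t))\ge c(\gamma,M,m)\,\epsilon^{1/6}$.
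\item[(ii)] For each $E_0<E_8$ there is $\epsilon_0(\gamma,M,E_0)>0$ such that $T_*=\infty$ whenever $E(\Xin)\le E_0$ and $\epsilon<\epsilon_0$. The solution converges in every $C^k$ to a circle $\X^\infty$, and
\[
\abs{\X(t)}_\star\ge c,\qquad \norm{\X(t)-\X^\infty}_2\le Ce^{-c\abs{\log\epsilon}t}\qquad(t\ge0),
\]
where $c,C>0$ depend only on $E_0$.
\end{enumerate}
\end{theorem}

The underlying local theory needs no smallness of $\epsilon$.

\begin{theorem}[Filaments of any radius]\label{thm:local}
Let $0<\epsilon<1/(2\pi)$ and let $\Xin\in H^\gamma$ be inextensible and admissible.
\begin{enumerate}
\item[(i)] Equation \eqref{eq:evol} has a unique maximal solution. It depends continuously on $\Xin$ in $H^\gamma$ and is real analytic on $\T\times(0,T_*)$. If $T_*<\infty$, then
\begin{equation}\label{eq:blowup}
\norm{\X(t)}_\gamma+(\rho(\X(t))-\epsilon)^{-1}\to\infty\quad\text{as }t\uparrow T_*.
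\end{equation}
\item[(ii)] If $T_*=\infty$ and $\inf_t\rho(\X(t))>\epsilon$, then $\X(t)$ converges in every $C^k$ to an elastica.
\item[(iii)] If $\Xin$ is close enough to a circle in $H^\gamma$, depending on $\epsilon$, then $T_*=\infty$ and $\X(t)$ converges exponentially in every $C^k$ to a circle.
\end{enumerate}
\end{theorem}

Since Theorem \ref{thm:global} is uniform in $\epsilon$, we can let the radius vanish. The limit is resistive force theory,
\begin{equation}\label{eq:RFT}
\mc R_0(\Y)\Y_t=-\Y_{ssss}+(\tau\Y_s)_s,\quad\abs{\Y_s}=1,\qquad
\mc R_0(\Y)=4\pi\big({\bf I}-\tfrac12\Y_s\otimes\Y_s\big).
\end{equation}
By \cite{AO}, each inextensible $H^2$ datum has a global \emph{energy solution} of \eqref{eq:RFT}: on bounded time intervals, $\Y\in C_tH^2\cap L^2_tH^4\cap H^1_tL^2$ and $\tau\in L^2_tH^1$.

\begin{theorem}[Vanishing radius]\label{thm:RFT}
Let $\Xin\in H^\gamma$ be inextensible, and suppose that the solution $\Y$ of \eqref{eq:RFT} with this datum is embedded for $0\le t\le T$. Then the solution $\X^\epsilon$ of \eqref{eq:evol} has $T_*>T/L$ for small $\epsilon$, and
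\[
\sup_{0\le t\le T}\norm{\X^\epsilon(t/L)-\Y(t)}_2\to0\quad\text{as }\epsilon\to0.
\]
If also $E(\Y(T))<E_8$, then for small $\epsilon$ the solution $\X^\epsilon$ is global and converges to a circle.
\end{theorem}

One might hope that every smooth admissible datum has a global solution. This is false, and the hypotheses above reflect real obstructions.

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $\eta>0$.
\begin{enumerate}
\item[(i)] For every $\epsilon<1/(2\pi)$ there is a smooth, inextensible, admissible, convex planar curve within distance $\eta$ of a circle in $H^{5/2}$ for which $T_*<\eta$.
\item[(ii)] There is a smooth, inextensible, embedded $\Xin$ with $E(\Xin)<E_8+\eta$ such that $\inf_{t<T_*}\abs{\X^\epsilon(t)}_\star\to0$ as $\epsilon\to0$.
\item[(iii)] If $\Xin$ in Theorem \ref{thm:local} is neither an unknot nor a torus knot, then $T_*<\infty$ or $\liminf_{t\to\infty}\rho(\X(t))=\epsilon$.
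\end{enumerate}
\end{theorem}

By (i), Theorems \ref{thm:global} and \ref{thm:local}(iii) fail for $\gamma=5/2$. By (ii), the constant $E_8$ in Theorem \ref{thm:global}(ii) cannot be increased without losing the uniform bound on $\abs{\X}_\star$. The framework of \cite{O2} requires $\rho\ge4\epsilon$, so the data in (iii) have no global solution in that framework for any $\epsilon$. We do not determine whether strands that are pressed together, as in (ii) and (iii), can touch in finite time. Nor do we identify which term in \eqref{eq:blowup} diverges in (i).

The proofs use the quadratic form of $\mc L_\epsilon^{-1}$ in place of a symbol decomposition. The central estimate, Proposition \ref{prop:D}, is the inequality
\[
\dot D\le C\big(LD+D^2+\epsilon D^{5/2}\big)
\]
for the viscous dissipation $D$. The energy bounds $\int D\,dt$, which controls the first two terms. The last term is supercritical, but it carries a factor of $\epsilon$.

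After reviewing the literature, we set up the resistance form and the tension in sections \ref{subsec:form} and \ref{subsec:sol}. They are estimated in sections \ref{sec:form} and \ref{sec:tension}. Section \ref{sec:evol} proves Theorems \ref{thm:global}--\ref{thm:RFT}, and section \ref{sec:sharp} proves Theorem \ref{thm:sharp}.

\subsection{Earlier work and related models}
Mori, Ohm and Spirn \cite{MOS} introduced the NtD map through its variational formulation. They proved Korn, pressure and trace estimates with explicit dependence on $\epsilon$, and compared the solution with a line distribution of Stokeslets. Section \ref{sec:form} and Appendix \ref{app:RFT} follow their approach. The additional point is that our constants depend on the curvature only through $E$, provided it does not exceed $\epsilon^{-1/2}$. The local theory of \cite{O2} rests on the decomposition of $\mc L_\epsilon$ in \cite{O1}.

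The closest global results concern simpler force-to-velocity maps. Albritton and Ohm \cite{AO} treat \eqref{eq:RFT} as a gradient flow and prove convergence to elasticae by a {\L}ojasiewicz inequality. We use the same method, which goes back to Simon \cite{Si}. Ohm \cite{O3} replaces $\mc L_\epsilon$ by an operator built from the multipliers of a straight cylinder, so that the filament may pass through itself. For that model she proves global well-posedness in $H^2$ and convergence to \eqref{eq:RFT} at a logarithmic rate. She suggests that the full problem should be globally well-posed when the large-scale geometry is controlled, and Theorem \ref{thm:global}(i) confirms this. Theorem \ref{thm:RFT} is the counterpart of her limit theorem for the full problem, without a rate. For inextensible filaments in a planar fluid, see \cite{GKM,Zh}.

The threshold $E_8$ comes from the theory of elastic flows. We use the following results of Miura \cite[Theorem 1.1 and Section 4]{Mi}, which extend work of M\"uller and Rupp \cite{MR}, and of Langer and Singer \cite{LS}.
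\begin{enumerate}
\item[(E1)] An inextensible closed $H^2$ curve with $E<E_8$ is embedded.
\item[(E2)] An elastica with $E<E_8$ is a circle.
\item[(E3)] An embedded elastica is an unknot or a torus knot.
\end{enumerate}
The idea of lifting the figure-eight out of its plane, used for Theorem \ref{thm:sharp}(ii), is due to Miura, M\"uller and Rupp \cite{MMR}.

\subsection{The NtD map and the resistance form}\label{subsec:form}
We recall three facts about the reach, from \cite{LSDR}, \cite[Theorem 4.8]{Fe} and \cite{GMSM} respectively.
\begin{enumerate}
\item[(R1)] For a $C^2$ embedding, $\rho$ is the smaller of the least radius of curvature and half the length of the shortest chord normal to the curve at both ends. In particular, admissibility is an open condition in $C^2$.
\item[(R2)] For $r<\rho$, the nearest point projection has Lipschitz constant at most $\rho/(\rho-r)$ on the closed $r$-neighborhood of the curve.
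\item[(R3)] For $\rho_0>0$, the inextensible embedded curves with $\rho\ge\rho_0$ are $C^{1,1}$ and form a compact subset of $C^1$ modulo translations.
\end{enumerate}
Near an admissible curve we write $\bx=\X(s)+\bz$ with $\bz\perp\X_s(s)$ and $r=\abs{\bz}$, and we denote the label $s$ by $\mathsf s(\bx)$. If $\X$ is inextensible and $J=1-\X_{ss}\cdot\bz$, then
\begin{equation}\label{eq:coords}
\nabla\mathsf s=\X_s/J,\qquad d\bx=Jr\,dr\,d\theta\,ds,\qquad\mc J_\epsilon=\epsilon J.
\end{equation}

Let $\dot H^1=\{\bu\in L^6:\nabla\bu\in L^2\}$ on $\Omega=\Omega_{\X}$, let $\dot H^1_0$ be the subspace with zero trace, and let $\mc E(\bu)=\sym\nabla\bu$. For $\bv\in H^{1/2}(\T)$, let $(\bu_{\bv},p_{\bv})\in\dot H^1\times L^2$ be the Stokes flow with boundary value $\bv\circ\mathsf s$. The \emph{resistance form} is
\begin{equation}\label{eq:form}
a_{\X}(\bv,\bw)=\int_\Omega2\mc E(\bu_{\bv}):\mc E(\bu_{\bw})\,d\bx=\int_\Omega\bm\sigma[\bu_{\bv}]:\nabla\bphi\,d\bx,
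\end{equation}
where $\bphi\in\dot H^1$ is any field with trace $\bw\circ\mathsf s$. We abbreviate $a_{\X}(\bv)=a_{\X}(\bv,\bv)$ and write $\ip{\cdot,\cdot}$ for the $L^2(\T)$ pairing. In weak form, the definition of the NtD map is
\[
\bv=\mc L_\epsilon(\X)\ff\quad\Longleftrightarrow\quad a_{\X}(\bv,\bw)=\ip{\ff,\bw}\ \text{ for all }\bw\in H^{1/2}.
\]

Let $\beta(\Omega)$ be the least constant such that each $q\in L^2(\Omega)$ equals $\dv\bphi$ for some $\bphi\in\dot H^1_0$ with $\norm{\nabla\bphi}_{L^2}\le\beta\norm{q}_{L^2}$. It is finite for exterior Lipschitz domains \cite[Chapter III]{Ga}. For $\bphi\in\dot H^1_0$, integration by parts gives
\[
\int_\Omega\p_ju_i\,\dv\bphi=\sum_k\int_\Omega\big(\mc E_{ij}\p_k\phi_k+\mc E_{ik}\p_j\phi_k-\mc E_{jk}\p_i\phi_k\big).
\]
Take $\dv\bphi=\p_ju_i$ here, and $\dv\bphi=p$ in the Stokes equations. Together with \eqref{eq:form}, this yields
\begin{equation}\label{eq:korn}
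a_{\X}(\bv)\simeq\norm{\nabla\bu_{\bv}}_{L^2}^2+\norm{p_{\bv}}_{L^2}^2\simeq
N_{\X}(\bv):=\inf\big\{\norm{\nabla\bphi}_{L^2}^2:\bphi\in\dot H^1,\ \bphi|_{\p\Omega}=\bv\circ\mathsf s\big\},
\end{equation}
with constants depending only on $\beta(\Omega)$. By the trace theorem, $a_{\X}(\bv)\simeq\norm{\bv}_{1/2}^2$ for fixed $\X$ and $\epsilon$. Thus $\mc L_\epsilon(\X):H^{-1/2}\to H^{1/2}$ is a symmetric, coercive isomorphism.

\subsection{Inextensibility and the notion of solution}\label{subsec:sol}
Let $\X$ be admissible. The map $\tau\mapsto(\tau\X_s)_s$ is injective, because the tangent of a closed curve is not everywhere parallel to one vector. Taking the product with $\X_s$ shows that $\norm{\tau}_{1/2}\le C(\norm{(\tau\X_s)_s}_{-1/2}+\norm{\tau})$, and compactness removes the last term. By the Lax--Milgram lemma, each $\bm g\in H^{-1/2}$ therefore determines a unique $\tau\in H^{1/2}$ such that
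\begin{equation}\label{eq:M}
\mc M(\X)\bm g:=\mc L_\epsilon(\X)[\bm g+(\tau\X_s)_s]\quad\text{satisfies}\quad\X_s\cdot\p_s\mc M(\X)\bm g=0.
\end{equation}
This is the tension determination problem of \cite{O2} in weak form. It turns \eqref{eq:evol} into $\X_t=-\mc M(\X)\X_{ssss}$. A \emph{solution} on $[0,T)$ is a family of inextensible admissible curves which satisfies this equation and lies in
\begin{equation}\label{eq:class}
C([0,T);H^\gamma)\cap C((0,T);H^{7/2})\cap C^1((0,T);H^{1/2}).
\end{equation}
The solutions of \cite{O2} belong to this class, so ours extend them. Every solution satisfies
\begin{equation}\label{eq:energy}
\frac{d}{dt}E(\X)=-D,\qquad D:=a_{\X}(\X_t).
\end{equation}

\section{The resistance form about a curved filament}\label{sec:form}

\subsection{Dependence on the centerline}
Let $\Y$ and $\X$ be admissible, with unit tangents $\bm a$ and $\bm b$ satisfying $\abs{\bm a-\bm b}\le1$. With $K=\bm b\otimes\bm a-\bm a\otimes\bm b$, the rotation $R={\bf I}+K+(1+\bm a\cdot\bm b)^{-1}K^2$ takes $\bm a$ to $\bm b$. On the closed tube about $\Y$, set
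\begin{equation}\label{eq:Psi}
\Psi(\Y(s)+\bz)=\X(s)+R(s)\bz.
\end{equation}
Extend $\Psi-{\rm id}$ to $\R^3$ by Whitney's linear extension operator, which increases Lipschitz constants by at most an absolute factor. If $\Lip(\Psi-{\rm id})\le\frac12$, then $\Psi$ is a bi-Lipschitz homeomorphism of $\R^3$. It maps $\Omega_{\Y}$ onto $\Omega_{\X}$ and preserves the labels on the boundary.

\begin{lemma}[Perturbation of the centerline]\label{lem:pert}
\leavevmode
\begin{enumerate}
\item[(a)] If $\delta=\Lip(\Psi-{\rm id})$ is small in terms of $\beta=\beta(\Omega_{\Y})$, then
\[
\abs{a_{\X}(\bv,\bw)-a_{\Y}(\bv,\bw)}\le C(\beta)\,\delta\,a_{\Y}(\bv)^{1/2}a_{\Y}(\bw)^{1/2}.
\]
\item[(b)] The form $a_{\X}$ and the operators $\mc L_\epsilon(\X)$ and $\mc M(\X)$ are real analytic functions of the admissible curve $\X\in C^2$.
\item[(c)] Let $t\mapsto\X(t)$ be a $C^1$ family of inextensible admissible curves in $C^2$, and let $\dot a=\frac{d}{dt}a_{\X(t)}$. For any bounded Lipschitz field $\bm V$ equal to $\X_t-(\X_{ts}\cdot\bz)\X_s$ on $\p\Omega_{\X}$,
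\[
\abs{\dot a(\bv,\bv)}\le C\int_{\Omega_{\X}}\abs{\nabla\bm V}\big(\abs{\nabla\bu_{\bv}}^2+p_{\bv}^2\big)\,d\bx,
\]
with $C$ absolute.
\end{enumerate}
\end{lemma}

\begin{proof}
With $G=(\nabla\Psi)^{-1}$, define
\[
\mc B_\Psi\big((\bu,p),(\bphi,q)\big)=\int_{\Omega_{\Y}}\big[2\sym(\nabla\bu\,G):\sym(\nabla\bphi\,G)-p\tr(\nabla\bphi\,G)-q\tr(\nabla\bu\,G)\big]\det\nabla\Psi\,d\bx.
\]
Let $W_{\bv}$ be the pullback by $\Psi$ of the Stokes flow $(\bu_{\bv},p_{\bv})$ in $\Omega_{\X}$. It is characterized by its trace, which does not depend on $\X$, and by $\mc B_\Psi(W_{\bv},\cdot)=0$ on $\dot H^1_0\times L^2$. Moreover $a_{\X}(\bv,\bw)=\mc B_\Psi(W_{\bv},W_{\bw})$.

The form $\mc B_\Psi$ is analytic in $\nabla\Psi\in L^\infty$. The Stokes form $\mc B_{\rm id}$ is invertible on $\dot H^1_0\times L^2$, with inverse bounded in terms of $\beta$. A Neumann series and \eqref{eq:korn} give (a). Since $\nabla\Psi\in L^\infty$ is analytic in $\X\in C^2$, so is $a_{\X}$. The operators in (b) are obtained from it by inversions and products.

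For (c), take $\Y=\X(t_0)$. The time derivative of $W_{\bv}$ lies in $\dot H^1_0\times L^2$, so $\dot a(\bv,\bv)=\dot{\mc B}(W_{\bv},W_{\bv})$. This proves the bound for $\bm V=\dot\Psi$, which by \eqref{eq:Psi} has the stated boundary value. For any other $\bm V$, replace $\Psi$ on $\Omega_{\Y}$ by $\Psi+(t-t_0)(\bm V-\dot\Psi(t_0))$.
\end{proof}

\subsection{Thin filaments}
Let $\mc K_\epsilon(E_0,m)$ be the set of inextensible $C^2$ curves with
\[
E(\X)\le E_0,\qquad\abs{\X}_\star\ge m,\qquad\norm{\X_{ss}}_{L^\infty}\le\epsilon^{-1/2}.
\]
These curves satisfy $\abs{\X_s(s)-\X_s(s')}^2\le2E_0\abs{s-s'}$, so a chord normal to the curve has $\abs{s-s'}\ge1/(2E_0)$. By (R1),
\begin{equation}\label{eq:reach}
\rho(\X)\ge\min\big\{\norm{\X_{ss}}_{L^\infty}^{-1},\ m/(4E_0)\big\}.
\end{equation}
In particular $\rho(\X)\ge\epsilon^{1/2}$ for small $\epsilon$.

\begin{proposition}[Uniform resistance bounds]\label{prop:thin}
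For $\epsilon<\epsilon_0(E_0,m)$ and $\X\in\mc K_\epsilon(E_0,m)$, we have $\beta(\Omega_{\X})\le C$ and
\begin{equation}\label{eq:twosided}
c\big(L^{-1}\norm{\bv}^2+\epsilon\norm{\bv}_{1/2}^2\big)\le a_{\X}(\bv)\le C\big(L^{-1}\norm{\bv}^2+\epsilon^{3/4}\norm{\bv}_{1/2}^2\big),
\end{equation}
where $c,C>0$ depend only on $E_0$ and $m$.
\end{proposition}

\begin{proof}
Translate all curves so that $\X(0)=0$. For $\Y\in\mc K_\epsilon$, (R2) shows that $\mathsf s$ and $\bz$ have Lipschitz constants at most $2/m$ and $3$ on the tube. Also $\abs{R_s}\le C(\abs{\X_{ss}}+\abs{\Y_{ss}})$. Hence, for $\X,\Y\in\mc K_\epsilon$ with $\abs{\X_s-\Y_s}\le1$,
\begin{equation}\label{eq:lip}
\Lip(\Psi-{\rm id})\le C(m)\big(\norm{\X_s-\Y_s}_{L^\infty}+\epsilon^{1/2}\big).
\end{equation}
The sets $\mc K_\epsilon$ increase as $\epsilon\downarrow0$, and their union is precompact in $C^1$. We can thus choose finitely many curves $\Y$ in this union so that, for small $\epsilon$, each $\X\in\mc K_\epsilon$ has $\Lip(\Psi-{\rm id})\le\frac12$ for one of them. Fix such a $\Y$ and put $r_0=\rho(\Y)/2$. Constants may now depend on $\Y$.

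\emph{The divergence equation.} A bounded domain is a John domain with constant $c$ if each point can be joined to a fixed center by a path whose distance from the boundary is at least $c$ times the length traveled. On such a domain, $\dv\bphi=q$ is solvable in $H^1_0$ for each $q\in L^2$ of mean zero, and $\norm{\nabla\bphi}_{L^2}\le C(c)\norm{q}_{L^2}$ \cite{ADM}.

The domains $\Omega_{\Y}\cap B_{10}$ are John domains uniformly for small $\epsilon$. Indeed, a point near the tube can move radially out to $r=r_0$ and then continue in a fixed domain. The John property is bi-Lipschitz invariant, so it holds uniformly for $\Psi(\Omega_{\Y}\cap B_{10})\supset\Omega_{\X}\cap B_3$. Any $q\in L^2(\Omega_{\X})$ splits boundedly into a function of mean zero supported in $B_3$ and a function supported in the fixed exterior domain $\{\abs{\bx}>1\}$. Solving for each part gives $\beta(\Omega_{\X})\le C$. By \eqref{eq:korn}, $a_{\X}\simeq N_{\X}\simeq N_{\Y}$, and it remains to estimate $N_{\Y}$.

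\emph{Lower bound.} In coordinates $(s,r,\theta)$ built from a periodic $C^1$ frame, the metric on $\{r<r_0\}$ is equivalent to that of a straight cylinder. Let $\bphi$ have trace $\bv$. Then
\[
\abs{\bv(s)-\bphi(s,r_0,\theta)}^2\le\log(r_0/\epsilon)\int_\epsilon^{r_0}\abs{\p_r\bphi}^2r\,dr,
\]
and the $L^2$ norm of $\bphi$ on $\{r=r_0\}$ is at most $C\norm{\nabla\bphi}_{L^2}$. Thus $\norm{\bv}^2\le CLN_{\Y}(\bv)$. For each Fourier mode $k\ne0$ in $s$, the one-dimensional trace inequality gives
\[
\epsilon\abs{k}\abs{\hat\bv_k}^2\le C\int_\epsilon^{r_0}\big(\abs{\p_r\hat\bphi_k}^2+k^2\abs{\hat\bphi_k}^2\big)r\,dr.
\]
Summing in $k$ and integrating in $\theta$ completes the lower bound.

\emph{Upper bound.} Take $\bphi=\sum_k\chi_k(r)\hat\bv_ke^{2\pi iks}$, where
\[
\chi_k(r)=\begin{cases}4L^{-1}\log_+(\epsilon^{3/4}/r),&\abs{k}\le\epsilon^{-3/4},\\ (1-\abs{k}(r-\epsilon))_+,&\abs{k}>\epsilon^{-3/4}.\end{cases}
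\]
The integral $\int_\epsilon^\infty(\abs{\chi_k'}^2+k^2\chi_k^2)r\,dr$ is at most $C/L$ in the first case. In the second it is at most $C(1+\epsilon\abs{k})\le C\epsilon^{3/4}\abs{k}$.
\end{proof}

The limit of $La_{\X}$ is identified by the next lemma, which is proved in Appendix \ref{app:RFT}.

\begin{lemma}[Leading order resistance]\label{lem:limit}
For each smooth $\bw$, as $\epsilon\to0$,
\[
\abs{La_{\X}(\bv,\bw)-\ip{\bv,\mc R_0(\X)\bw}}\le o(1)\,(La_{\X}(\bv))^{1/2}
\]
uniformly in $\X\in\mc K_\epsilon(E_0,m)$ and $\bv\in H^{1/2}$.
\end{lemma}

\subsection{Barely admissible filaments}
For Theorem \ref{thm:sharp}(i) we need bounds that survive as the curvature approaches $1/\epsilon$.

\begin{lemma}[Bounds without a curvature margin]\label{lem:wide}
Let $\Y$ be an inextensible $C^{1,1}$ embedding with $\rho(\Y)>\epsilon$. There are $\delta,c,C>0$, depending on $\Y$ and $\epsilon$, such that every inextensible admissible $\X$ with $\norm{\X-\Y}_{L^\infty}\le\delta$ satisfies
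\[
c\norm{\bv}^2\le a_{\X}(\bv)\le C\norm{\bv}_{1/2}^2.
\]
\end{lemma}

\begin{proof}
Let $d_{\X}$ and $d_{\Y}$ be the distance functions of the two curves. Take a cutoff $0\le\chi\le1$, compactly supported in $\{0<d_{\Y}<\rho(\Y)\}$ and equal to $1$ near $\p\Omega_{\Y}$. On its support, $\nabla d_{\Y}$ is Lipschitz and $\abs{d_{\X}-d_{\Y}}\le\delta$. By compactness, nearest points on $\X$ converge uniformly there to the unique nearest point on $\Y$ as $\delta\to0$. So $\nabla d_{\X}\to\nabla d_{\Y}$ in $L^\infty$ on that set, and
\[
\Theta={\rm id}+\chi\,(d_{\X}-d_{\Y})\nabla d_{\Y}
\]
has $\Lip(\Theta-{\rm id})\to0$. For small $\delta$ we have $d_{\Y}\circ\Theta=\chi d_{\X}+(1-\chi)d_{\Y}$, and $d_{\X}-\epsilon$ and $d_{\Y}-\epsilon$ have the same sign wherever $\chi\ne1$. Hence $\Theta$ maps $\Omega_{\X}$ onto $\Omega_{\Y}$. The transported divergence is a small perturbation of the divergence on $\Omega_{\Y}$, so $\beta(\Omega_{\X})\le C$. By \eqref{eq:korn},
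\[
a_{\X}(\bv)\simeq\norm{S\bv}_{H^{1/2}(\p\Omega_{\Y})}^2,\qquad S\bv=\bv\circ\mathsf s_{\X}\circ\Theta^{-1}.
\]

Since $\int_0^{2\pi}J\,d\theta=2\pi$, we have $\norm{S\bv}_{L^q}\simeq\norm{\bv}_{L^q}$ for $q=2,4$. The case $q=2$ gives the lower bound. Next, $\epsilon\abs{\X_{ss}}\le1$ implies $J\ge1-\abs{\cos(\theta-\theta_0(s))}$ for some angle $\theta_0(s)$. Therefore $\int_0^{2\pi}J^{-1/3}d\theta\le C$, and \eqref{eq:coords} gives
\[
\int_{\p\Omega_{\X}}\abs{\nabla(\bv\circ\mathsf s)}^{4/3}\,dS=\epsilon\int_\T\int_0^{2\pi}\abs{\bv_s}^{4/3}J^{-1/3}\,d\theta\,ds\le C\norm{\bv_s}_{L^{4/3}}^{4/3}.
\]
So $S$ is uniformly bounded on $L^4$ and on $W^{1,4/3}$. The complex interpolation identity $[L^4,W^{1,4/3}]_{1/2}=H^{1/2}$ gives the upper bound.
\end{proof}

\section{The tension and the elastic force}\label{sec:tension}
In this section $\X\in H^{7/2}$ is inextensible with $E(\X)\le E_0$, the function $\tau\in H^{1/2}$ is arbitrary, and $\ff=-\X_{ssss}+(\tau\X_s)_s$. The fluid plays no role.

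\subsection{Recovering the tension from the force}
Let $\FF$ be the primitive of $\ff$ with mean zero. Then $\tau\X_s-\X_{sss}=\FF+\FF_0$ for a constant vector $\FF_0$. Put $P={\bf I}-\X_s\otimes\X_s$ and $\bar P=\int_\T P\,ds$. Using $\X_s\cdot\X_{sss}=-\abs{\X_{ss}}^2$ and $\int\X_{sss}=0$, we find
\begin{equation}\label{eq:tau}
\begin{gathered}
\tau=(\FF+\FF_0)\cdot\X_s-\abs{\X_{ss}}^2,\qquad
\X_{sss}=-P(\FF+\FF_0)-\abs{\X_{ss}}^2\X_s,\\
\bar P\FF_0=-\int_\T\big(P\FF+\abs{\X_{ss}}^2\X_s\big)\,ds.
\end{gathered}
\end{equation}

\begin{lemma}[The force controls the curve]\label{lem:force}
With $C=C(E_0)$, we have $\abs{\FF_0}\le C(1+\norm{\ff}_{-1})$ and
\[
\norm{\X_s}_{2+\ell}+\norm{\tau}_\ell\le C(1+\norm{\ff}_{\ell-1}),\qquad0\le\ell\le1.
\]
If $\norm{\ff_n}_{-1/2}\to0$ along a sequence with $E\le E_0$, then after translations a subsequence of $(\X_n,\tau_n)$ converges in $H^3\times L^2$ to an elastica and its tension.
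\end{lemma}

\begin{proof}
The matrix $\bar P$ is positive definite for every closed curve. By compactness in $C^1$, $\bar P\ge c(E_0){\bf I}$, which bounds $\FF_0$. Multiplication by $\X_s\in H^1$ is bounded on $H^\ell$, and interpolation with the energy gives
\[
\big\|\abs{\X_{ss}}^2\big\|_\ell\le C\norm{\X_{ss}}_{L^\infty}\norm{\X_{ss}}_\ell\le C\norm{\X_{ss}}_{1+\ell}^{(\ell+1/2)/(\ell+1)}.
\]
The exponent is less than one, so this term can be absorbed in the second identity of \eqref{eq:tau}. The first identity then bounds $\tau$. The last assertion follows from the case $\ell=\frac12$ and compact embedding.
\end{proof}

\subsection{Gradient inequalities}

\begin{lemma}[Gradient inequalities]\label{lem:LS}
\leavevmode
\begin{enumerate}
\item[(a)] Let $\wt E=E(\X)-2\pi^2$. There is a circle $\bm C$ with $\norm{\X-\bm C}_2^2\le C\wt E$. If $E_0<E_8$, then $\wt E\le C(E_0)\norm{\ff}_{-1/2}^2$.
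\item[(b)] For each elastica $\Y$ there are $\delta,C>0$ and $\vartheta\in(0,\frac12]$ such that
\[
\abs{E(\X)-E(\Y)}^{1-\vartheta}\le C\norm{\ff}_{-1/2}\quad\text{whenever }\norm{\X-\Y}_3\le\delta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Q(\X,\Z)=\ip{\X_{ss},\Z_{ss}}-4\pi^2\ip{\X_s,\Z_s}$. Then $2\wt E=Q(\X,\X)$ is comparable to the squared $H^2$ norm of the modes $\abs{k}\ge2$ of $\X$. The remaining modes parameterize an ellipse, possibly degenerate, with speed $1+O(\wt E^{1/2})$. Replacing both semiaxes by $1/(2\pi)$ produces $\bm C$.

If the second bound fails, there is a sequence with $\norm{\ff}_{-1/2}^2=o(\wt E)$. By Lemma \ref{lem:force} and (E2), a subsequence converges to a circle, so $\tau\to-4\pi^2$ in $L^2$. Put $\Z=\X-\bm C$. Then $\X_s\cdot\Z_s=\frac12\abs{\Z_s}^2$ and $Q(\X,\bm C)=0$. Hence
\[
-\ip{\ff,\Z}=Q(\X,\X)+\frac12\int_\T(\tau+4\pi^2)\abs{\Z_s}^2\,ds=(2+o(1))\wt E.
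\]
The left side is $o(\wt E)$, a contradiction.

(b) We use the abstract {\L}ojasiewicz--Simon inequality \cite{FM}. If $\mc G$ is analytic on a Hilbert space $V$ and its Hessian $V\to V'$ at a critical point $x_0$ is Fredholm of index zero, then $\abs{\mc G(x)-\mc G(x_0)}^{1-\vartheta}\le C\norm{\mc G'(x)}_{V'}$ near $x_0$. Take
\[
\mc G(\X,\tau)=E(\X)+\tfrac12\ip{\tau,\abs{\X_s}^2-1}\quad\text{on }V=H^2\times H^{-1}.
\]
The pair $(\Y,\tau_{\Y})$ is a critical point, and it is smooth by \eqref{eq:tau}. The Hessian there is a compact perturbation of
\[
(\Z,\varsigma)\mapsto\big(\Z+\Z_{ssss}-(\varsigma\Y_s)_s,\ \Y_s\cdot\Z_s\big).
\]
This saddle point operator is invertible, because $\Z\mapsto\Y_s\cdot\Z_s$ maps $H^2$ onto $H^1$. Indeed, given $g\in H^1$, take $\Z_s=g\Y_s-P\bar P^{-1}\int g\Y_s$, with $P$ and $\bar P$ those of $\Y$.

For inextensible $\X$ we have $\mc G=E$ and $\mc G'=(-\ff,0)$. If $\norm{\X-\Y}_3$ and $\norm{\ff}_{-1/2}$ are small, then $\tau$ is close to $\tau_{\Y}$ by \eqref{eq:tau}, and (b) follows. If $\norm{\ff}_{-1/2}$ is not small, (b) holds after enlarging $C$.
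\end{proof}

\section{Evolution}\label{sec:evol}

\subsection{Proof of Theorem \ref{thm:local}(i)}
We extend \eqref{eq:evol} to a parabolic equation for curves that need not be inextensible. Let $\Lambda=(1-\p_s^2)^{1/2}$ and consider
\begin{equation}\label{eq:ext}
\X_t+A(\X)\X=0,\qquad A(\X)\Z=\mc M(\X)\Z_{ssss}+\X_s\Lambda^{-1}(\X_s\cdot\Z_{ssss}+3\X_{ss}\cdot\Z_{sss}).
\end{equation}
For $\Z=\X$ the added term equals $\frac12\X_s\Lambda^{-1}\p_s^3\abs{\X_s}^2$, so it vanishes on inextensible curves. By Lemma \ref{lem:pert}, the operator $A(\X):H^{7/2}\to H^{1/2}$ is analytic in the admissible curve $\X\in C^2$.

\emph{Parabolicity.} Let $\X$ be inextensible and admissible. Put $\bm g=\Z_{ssss}$ and $\tilde{\bm g}=\bm g+(\tau\X_s)_s$, with $\tau$ as in \eqref{eq:M}. Then
\[
\ip{\bm g,\mc M\bm g}=\ip{\tilde{\bm g},\mc L_\epsilon\tilde{\bm g}}\ge c\norm{\tilde{\bm g}}_{-1/2}^2,\qquad P\bm g=P\tilde{\bm g}-\tau\X_{ss}.
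\]
This controls the normal part of $\bm g$, and the added term in \eqref{eq:ext} contributes $\norm{\X_s\cdot\bm g}_{-1/2}^2$. Therefore
\[
\ip{\bm g,A(\X)\Z}\ge c\norm{\bm g}_{-1/2}^2-C\norm{\tau}^2-C\norm{\Z}_3^2.
\]
The maps $\Z\mapsto\tau\in L^2$ and $\Z\mapsto\Z\in H^3$ are compact on $H^{7/2}$. Ehrling's lemma now gives
\[
\ip{(1+\p_s^4)\Z,A(\X)\Z}\ge c\norm{\Z}_{7/2}^2-C\norm{\Z}_2^2.
\]
This is G{\aa}rding's inequality for the Gelfand triple $H^{7/2}\subset H^2\subset H^{1/2}$. It follows that $-A(\X)$ generates an analytic semigroup on $H^{1/2}$ with domain $H^{7/2}$ \cite[Section 3.6]{Ta}.

\emph{Existence.} Fix $\frac52<\gamma'<\min\{\gamma,3\}$. Let $O$ be the set of admissible $\X\in H^{\gamma'}$ for which $-A(\X)$ is such a generator. It is open and contains all inextensible admissible curves in $H^{\gamma'}$. We apply Amann's theorem for quasilinear equations with a locally Lipschitz family of generators (\cite[Section 12]{Am}, \cite[Theorem 1.1]{MW}). Each datum in $O\cap H^\gamma$ has a maximal solution of \eqref{eq:ext} in the class \eqref{eq:class}. It is unique among solutions that are H\"older continuous in $H^{\gamma'}$ up to $t=0$. The solutions form a local semiflow on $O\cap H^\gamma$, and in particular $T_*$ is lower semicontinuous.

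\emph{Analyticity.} We use Angenent's parameter trick \cite{An}. Restart the solution at a positive time, so that it belongs to
\[
\mathbb E=W^{1,6}(0,T;H^{1/2})\cap L^6(0,T;H^{7/2}).
\]
The trace space $B^3_{2,6}$ of $\mathbb E$ lies between $H^3$ and $H^{\gamma'}$. The map
\[
(\Z,\lambda,\mu,\Z_0)\mapsto\big(\Z_t+\lambda A(\Z)\Z-\mu\Z_s,\ \Z(0)-\Z_0\big)
\]
is analytic near $(\X,1,0,\X(0))$. On a Hilbert space, continuous families of generators of analytic semigroups with a common domain have maximal $L^6$ regularity, as do their lower order perturbations \cite{PS}. Hence the derivative in $\Z$ is an isomorphism from $\mathbb E$ onto $L^6(0,T;H^{1/2})\times B^3_{2,6}$, and the zero $\Z$ is analytic in $(\lambda,\mu,\Z_0)$.

By uniqueness, this zero is the solution with datum $\Z_0$ evaluated at $(s+\mu t,\lambda t)$. Thus $\X$ is analytic for $t>0$. Differentiating in $\mu$ also shows that, for an admissible elastica $\Y$ and $t>0$,
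\begin{equation}\label{eq:smooth}
\norm{\X(t+1)-\Y}_{C^k}\le C_k\norm{\X(t)-\Y}_3\quad\text{if }\norm{\X(t)-\Y}_3\text{ is small}.
\end{equation}

\emph{The constraint.} By \eqref{eq:M}, the function $g=\frac12(\abs{\X_s}^2-1)$ satisfies
\[
g_t=-(1+2g)\Lambda^{-1}g_{ssss}-g_s\Lambda^{-1}g_{sss}.
\]
Pairing with $\Lambda^2g$ gives
\[
\frac12\frac{d}{dt}\norm{g}_1^2\le-\norm{g_{ss}}_{1/2}^2+C\norm{g}_{C^1}\norm{g}_{5/2}^2.
\]
The right side is at most $C\norm{g}_1^2$ while $\norm{g}_{C^1}$ is small. Since $g$ is continuous in $C^1$ and $g(0)=0$, we get $g\equiv0$. So $\X$ solves \eqref{eq:evol}.

\emph{Uniqueness and continuation.} Any solution of \eqref{eq:evol} solves \eqref{eq:ext}. By \eqref{eq:energy}, it has $\X_t\in L^2_tH^{1/2}$ up to $t=0$. By interpolation it is H\"older continuous in $H^{\gamma'}$, so it is the solution constructed above. Finally, suppose that $T_*<\infty$ and that the quantity in \eqref{eq:blowup} is bounded along $t_n\uparrow T_*$. By (R3), a subsequence of $\X(t_n)$ converges to an admissible curve in $H^{\gamma''}$, for $\gamma'<\gamma''<\gamma$. Lower semicontinuity of the existence time in $H^{\gamma''}$ extends the solution past $T_*$, a contradiction. \qed

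\subsection{Growth of the dissipation}
We work in either of two settings.
\begin{enumerate}
\item[(A)] $\X(t)\in\mc K_\epsilon(E_0,m)$ and $\epsilon$ is small. Constants depend only on $E_0$ and $m$.
\item[(B)] $\epsilon$ is fixed and $\X(t)$ lies in a small $C^2$ neighborhood of an admissible curve $\Y$. Constants depend on $\epsilon$ and $\Y$.
\end{enumerate}
In both settings $\abs{\X}_\star\ge c$ and $\rho(\X)\ge(1+3\lambda)\epsilon$ for a constant $\lambda\in(0,1]$. The bounds \eqref{eq:korn} and \eqref{eq:twosided} hold uniformly, by Proposition \ref{prop:thin} in (A) and by perturbation in (B). Since $\ip{\ff,\bw}=a_{\X}(\X_t,\bw)$, they imply
\begin{equation}\label{eq:basic}
\norm{\X_t}^2\le CLD,\qquad\norm{\X_t}_{1/2}^2\le CD/\epsilon,\qquad\norm{\ff}_{-1/2}^2\le CD/L.
\end{equation}

\begin{proposition}[Dissipation inequality]\label{prop:D}
In either setting, for $t>0$,
\[
\dot D\le C\big(LD+D^2+\epsilon D^{5/2}\big).
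\]
\end{proposition}

\begin{proof}
Put $\bv=\X_t$. For each fixed smooth $\bw$,
\[
a_{\X}(\bv,\bw)+\ip{\X_{ss},\bw_{ss}}+\ip{\tau\X_s,\bw_s}=0.
\]
The solution is smooth, and $\tau$ is smooth in time with values in $H^{1/2}$ by \eqref{eq:M} and Lemma \ref{lem:pert}. Differentiate in $t$ and then set $\bw=\bv$. The term with $\tau_t$ vanishes because $\X_s\cdot\bv_s=0$. Since $\dot D=\dot a(\bv,\bv)+2a_{\X}(\bv_t,\bv)$, we obtain
\begin{equation}\label{eq:Ddot}
\dot D+2\norm{\bv_{ss}}^2=-2\int_\T\tau\abs{\bv_s}^2\,ds-\dot a(\bv,\bv).
\end{equation}

\emph{The tension term.} By \eqref{eq:twosided},
\[
\abs{\ip{\ff,\bw}}^2\le CD\big(L^{-1}\norm{\bw}^2+\epsilon^{3/4}\norm{\bw}_{1/2}^2\big).
\]
Split the Fourier modes according to which of the two weights is larger. This gives $\FF=\FF_1+\FF_2$ with $\norm{\FF_1}_1\le C(D/L)^{1/2}$ and $\norm{\FF_2}\le C\epsilon^{3/8}D^{1/2}$. By Lemma \ref{lem:force} and the inequality $\norm{\X_{ss}}_{L^\infty}^2\le C\norm{\X_{ss}}\norm{\X_{ss}}_1$, both $\abs{\FF_0}$ and $\norm{\X_{ss}}_{L^\infty}^2$ are at most $C(1+(D/L)^{1/2})$. Hence \eqref{eq:tau} gives $\abs{\tau}\le C(1+(D/L)^{1/2})+\abs{\FF_2}$. Using $\norm{\bv_s}_{L^4}^2\le C\norm{\bv}^{3/4}\norm{\bv_{ss}}^{5/4}$ and \eqref{eq:basic}, we find
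\begin{equation}\label{eq:tenterm}
\begin{aligned}
2\int_\T\abs{\tau}\abs{\bv_s}^2\,ds
&\le C\big(1+(D/L)^{1/2}\big)\norm{\bv}\norm{\bv_{ss}}+C\epsilon^{3/8}D^{1/2}\norm{\bv}^{3/4}\norm{\bv_{ss}}^{5/4}\\
&\le\norm{\bv_{ss}}^2+C\big(LD+D^2+\epsilon LD^{7/3}\big).
\end{aligned}
\end{equation}
The factors of $L$ cancel in the term $D^2$, which will be essential in section \ref{subsec:global}. By Young's inequality, $\epsilon LD^{7/3}\le D^2+C\epsilon D^{5/2}$.

\emph{The shape derivative.} Let $S_j=\{\epsilon<r<(1+j\lambda)\epsilon\}$ for $j=1,2$. On $S_2$ we have $J\simeq1$. Let $\bm h(s,r)=e^{-(r-\epsilon)\abs{\p_s}}\bv$ be the harmonic extension of $\bv$ to $\T\times(\epsilon,\infty)$, and write $[\bv]_\ell=\norm{\bv-\int\bv}_\ell$. The two-dimensional embedding $H^{1/3}\subset L^3$ and \eqref{eq:coords} give
\begin{equation}\label{eq:h}
\norm{\nabla\bm h}_{L^3(S_2)}\le C\epsilon^{1/3}[\bv]_{5/6},\qquad\norm{\nabla\bm h_s}_{L^3(S_2)}\le C\epsilon^{1/3}[\bv]_{11/6}.
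\end{equation}
Let $\bm V_1$ be the Whitney extension of $\bv\circ\mathsf s$ from the tube. Let $\chi(r)$ decrease linearly from $1$ to $0$ across $S_1$ and vanish beyond it. In Lemma \ref{lem:pert}(c), take $\bm V=\bm V_1-\chi\,(\bm h_s\cdot\bz)\X_s$. By (R2) and the maximum principle for $\bm h_s$,
\begin{equation}\label{eq:V}
\abs{\nabla\bm V}\le C\norm{\bv_s}_{L^\infty}+C\epsilon\abs{\nabla\bm h_s}\,{\bf 1}_{S_1}.
\end{equation}

Cover $S_1$, with bounded overlap, by balls $B$ of radius comparable to $\epsilon$ such that $2B\cap\Omega\subset S_2$. After rescaling by $\epsilon$, the boundary in each ball is a graph with bounded $C^2$ norm. The local $W^{1,3}$ estimate for the Stokes equations \cite[Chapter IV]{Ga}, applied to $(\bu,p)=(\bu_{\bv},p_{\bv})$, reads
\[
\norm{(\nabla\bu,p)}_{L^3(B\cap\Omega)}\le C\epsilon^{-1/2}\norm{(\nabla\bu,p)}_{L^2(2B\cap\Omega)}+C\norm{\nabla\bm h}_{L^3(2B\cap\Omega)}.
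\]
Sum the cubes of these inequalities and use \eqref{eq:korn} and \eqref{eq:h}. This gives
\[
\norm{(\nabla\bu,p)}_{L^3(S_1)}^2\le C\big(\epsilon^{-1}D+\epsilon^{2/3}[\bv]_{5/6}^2\big).
\]
Interpolation gives $[\bv]_{11/6}[\bv]_{5/6}^2\le C\norm{\bv}_{1/2}^{5/3}\norm{\bv_{ss}}^{4/3}$. By \eqref{eq:h}, \eqref{eq:V} and \eqref{eq:basic},
\begin{align*}
\abs{\dot a(\bv,\bv)}&\le C\norm{\bv_s}_{L^\infty}D+C\epsilon^{4/3}[\bv]_{11/6}\big(\epsilon^{-1}D+\epsilon^{2/3}[\bv]_{5/6}^2\big)\\
&\le C\norm{\bv_{ss}}D+C\epsilon^2(D/\epsilon)^{5/6}\norm{\bv_{ss}}^{4/3}\\
&\le\norm{\bv_{ss}}^2+C\big(D^2+\epsilon^{7/2}D^{5/2}\big).
\end{align*}
Inserting this and \eqref{eq:tenterm} in \eqref{eq:Ddot} proves the proposition.
\end{proof}

\subsection{Convergence to equilibrium}

\begin{lemma}[Trapping]\label{lem:trap}
Let $\Y$ be an admissible elastica. Suppose a solution satisfies $E(\X(t))\ge E(\Y)$ for all $t$, and $\norm{\X(t_0)-\Y}_3+D(t_0)\le\eta$ at some $t_0>0$. If $\eta$ is small, depending on $\Y$ and $\epsilon$, then $T_*=\infty$. After $t_0$ the solution stays in setting {\rm(B)} and is bounded in $H^{7/2}$, and it converges in every $C^k$ to an elastica.
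\end{lemma}

\begin{proof}
Choose $\delta$ so that setting (B) and Lemma \ref{lem:LS}(b) apply when $\norm{\X-\Y}_3\le\delta$. Put $\wt E=E(\X)-E(\Y)$, so that $\int_{t_0}^{T_*}D\le\wt E(t_0)\le C\eta$. Consider the maximal interval starting at $t_0$ on which $\norm{\X-\Y}_3\le\delta$ and $D\le1$.

On this interval $\dot D\le CD$, so $D\le C\eta$. Lemma \ref{lem:force} bounds $\X$ in $H^{7/2}$. While $\wt E>0$, Lemma \ref{lem:LS}(b) and \eqref{eq:basic} give
\[
-\frac{d}{dt}\wt E^\vartheta=\vartheta D\wt E^{\vartheta-1}\ge cD^{1/2}\ge c\norm{\X_t}.
\]
If $\wt E$ reaches zero, the solution is stationary from then on. In either case $\int\norm{\X_t}\,dt\le C\eta^\vartheta$. For small $\eta$, interpolation gives $\norm{\X-\Y}_3\le\delta/2$, and also $D\le\frac12$. By \eqref{eq:blowup}, the interval is $[t_0,\infty)$.

The solution converges in $L^2$, hence in $H^3$. The limit is an elastica because $D\to0$ along a sequence of times. Finally, \eqref{eq:smooth} gives convergence in $C^k$.
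\end{proof}

\begin{lemma}[Exponential decay]\label{lem:exp}
Suppose a global solution satisfies \eqref{eq:basic} and $E\le E_0<E_8$ for $t\ge t_0$. Then $\norm{\X(t)-\X^\infty}_2\le Ce^{-cL(t-t_0)}$ for $t\ge t_0$ and some circle $\X^\infty$. The constants depend only on $E_0$ and those in \eqref{eq:basic}.
\end{lemma}

\begin{proof}
Let $\wt E=E(\X)-2\pi^2$. Lemma \ref{lem:LS}(a) gives $L\wt E\le CD$, so $\wt E(t)\le E_0e^{-cL(t-t_0)}$. While $\wt E>0$, it also gives
\[
\norm{\X_t}\le C(LD)^{1/2}\le CD\wt E^{-1/2}=-2C\frac{d}{dt}\wt E^{1/2}.
\]
Thus $\X(t)$ has a limit $\X^\infty$ in $L^2$, and $\norm{\X(t)-\X^\infty}\le C\wt E(t)^{1/2}$. The circles $\bm C(t)$ of Lemma \ref{lem:LS}(a) converge to $\X^\infty$ at the same rate. They lie in a finite-dimensional space, so this convergence holds in $H^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(ii) and (iii)]
In (ii), Lemma \ref{lem:wide} and (R3) give $\norm{\ff}_{-1/2}^2\le CD$ for all $t>0$. Choose $t_n\to\infty$ with $D(t_n)\to0$. By Lemma \ref{lem:force} and (R3), translates of a subsequence of $\X(t_n)$ converge in $H^3$ to an admissible elastica $\Y$. Then $E(\X(t))\downarrow E(\Y)$, and Lemma \ref{lem:trap} applies to a translate of $\X$.

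In (iii), the circle $\Y$ is admissible, stationary, and minimizes $E$. By continuous dependence, $\X$ exists on $[0,1]$ and stays close to $\Y$ in $H^\gamma$. Since $\int_0^1D\le E(\Xin)-2\pi^2$, the dissipation is small at some $t_0\in(0,1)$. By Lemma \ref{lem:force} and interpolation, so is $\norm{\X(t_0)-\Y}_3$. Lemmas \ref{lem:trap} and \ref{lem:exp} give exponential convergence in $H^2$. Interpolation and \eqref{eq:smooth} upgrade it to $C^k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:global}}\label{subsec:global}
For (i), put $E_0=M^2$ and $\nu=\frac23(\gamma-2)$. The hypothesis $\gamma>\frac52$ means that $\nu>\frac13$. For small $\epsilon$, the datum lies in $\mc K_\epsilon(E_0,m)$ and is admissible, so Theorem \ref{thm:local} applies. Suppose that $\X(t)\in\mc K_\epsilon(E_0,m)$ on $[0,T]$, where $T<T_*$. We claim that
\begin{equation}\label{eq:claim}
D(t)\le C\epsilon^{-1}\omega^{\nu-1},\qquad\norm{\X_{ss}(t)}_{L^\infty}\le C\epsilon^{-1/6},\qquad\omega:=\min\{t/\epsilon,1\},
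\end{equation}
for $0<t\le T$, with $C=C(\gamma,M,m)$.

\emph{Step 1: the initial layer.} Let $\Z=\X(t)-\Xin$ and $I=\int_0^tD+\frac12\norm{\Z_{ss}}^2$. By \eqref{eq:basic}, $\norm{\Z}_{1/2}^2\le C(t/\epsilon)I$. Since $4-\gamma=\frac\nu2+2(1-\nu)$, the energy identity gives
\[
I=-\ip{\Xin_{ss},\Z_{ss}}\le CM\norm{\Z}_{1/2}^\nu\norm{\Z_{ss}}^{1-\nu}\le C(t/\epsilon)^{\nu/2}I^{1/2}.
\]
We also have $I\le CE_0$. Therefore
\begin{equation}\label{eq:layer}
\int_0^tD\,dt'+\norm{\Z_{ss}}^2\le C\omega^\nu.
\end{equation}

\emph{Step 2: the dissipation.} Fix $t$ and put $K=\epsilon^{-1}\omega^{\nu-1}\ge L$ and $y=L+D$. By \eqref{eq:layer}, there is $t_0\in(t-\epsilon\omega,t)$ with $y(t_0)\le CK$. Proposition \ref{prop:D} gives
\[
\frac{d}{dt}\log y\le C(1+\epsilon y^{1/2})D.
\]
Let $b$ be a large constant and assume $\epsilon\le1/b$. As long as $y\le bK$ in $[t_0,t]$, \eqref{eq:layer} yields
\[
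\log\frac{y}{y(t_0)}\le C\big(\omega^\nu+(b\epsilon)^{1/2}\omega^{(3\nu-1)/2}\big)\le2C.
\]
So $y\le C_1K$ with $C_1$ independent of $b$. Taking $b=2C_1$, continuity gives $y(t)\le C_1K$. This is the first bound in \eqref{eq:claim}.

\emph{Step 3: the curvature.} By Lemma \ref{lem:force}, $\norm{\X_{ss}}_{3/2}\le CK^{1/2}$. Split the Fourier series of $\X_{ss}$ at frequency $n=(\epsilon\omega)^{-1/3}$, and write $\X=\Xin+\Z$ in the low modes. Then
\[
\norm{\X_{ss}}_{L^\infty}\le C\big(M+n^{1/2}\norm{\Z_{ss}}+n^{-1}K^{1/2}\big)\le C\big(M+\epsilon^{-1/6}\omega^{(3\nu-1)/6}\big).
\]
This proves \eqref{eq:claim}.

For small $\epsilon$ we have $C\epsilon^{-1/6}<\epsilon^{-1/2}$. Hence the solution can leave $\mc K_\epsilon$ only through $\abs{\X}_\star=m$. Until then, \eqref{eq:reach} gives $\rho\ge c\epsilon^{1/6}$. Moreover, \eqref{eq:claim} and Lemma \ref{lem:force} bound $\norm{\X_s}_{5/2}$ away from $t=0$, and \eqref{eq:basic} bounds $\norm{\X}$ on bounded time intervals. So \eqref{eq:blowup} cannot occur first, which proves (i).

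For (ii), the inextensible curves with $E\le E_0$ form a compact subset of $C^1$ modulo translations. The function $\abs{\cdot}_\star$ is continuous on this set, and it is positive by (E1). Hence it exceeds some $m(E_0)>0$. Since the energy decreases, (i) gives $T_*=\infty$ and $\X(t)\in\mc K_\epsilon(E_0,m(E_0))$ for all $t$. Lemma \ref{lem:exp} and Theorem \ref{thm:local}(ii) finish the proof. \qed

\subsection{Proof of Theorem \ref{thm:RFT}}
We need a quantitative form of the uniqueness result in \cite{AO}. A proof is given in Appendix \ref{app:stab}.

\begin{lemma}[Stability of resistive force theory]\label{lem:stab}
If $\Y^1$ and $\Y^2$ are energy solutions of \eqref{eq:RFT} on $[0,T]$ with $E\le E_0$, then $\Z=\Y^1-\Y^2$ satisfies
\[
\norm{\Z}_{L^\infty_tH^2}+\norm{\Z_t}_{L^2_tL^2}+\norm{\tau^1-\tau^2}_{L^2_tH^1}\le C(T,E_0)\norm{\Z(0)}_2.
\]
\end{lemma}

Choose $T'>T$ and $m>0$ with $\abs{\Y}_\star\ge2m$ on $[0,T']$. Let $\Y^\epsilon(t)=\X^\epsilon(t/L)$, and let $T_\epsilon$ be the smaller of $T'$ and the first time at which $\abs{\Y^\epsilon}_\star=m$. By section \ref{subsec:global}, $\Y^\epsilon$ exists and lies in $\mc K_\epsilon$ on $[0,T_\epsilon]$. There,
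\begin{equation}\label{eq:rescaled}
La_{\Y^\epsilon}(\Y^\epsilon_t,\bw)=\ip{\ff^\epsilon,\bw},\qquad\int_0^{T_\epsilon}La_{\Y^\epsilon}(\Y^\epsilon_t)\,dt\le E(\Xin).
\end{equation}
By \eqref{eq:twosided} and Lemma \ref{lem:force}, $\Y^\epsilon$ is bounded in $L^\infty_tH^2\cap H^1_tL^2\cap L^2_tH^{7/2}$, and its tension is bounded in $L^2_tH^{1/2}$.

Keep $\Y^\epsilon$ constant after $T_\epsilon$. Every sequence $\epsilon\to0$ has a subsequence along which $T_\epsilon\to T_0$ and $\Y^\epsilon$ converges in $C([0,T'];C^1)$. We may also assume weak convergence in the spaces above, locally in $[0,T_0)$. By Lemma \ref{lem:limit}, we can pass to the limit in \eqref{eq:rescaled}, and the limit solves \eqref{eq:RFT} on $(0,T_0)$. Its force lies in $L^2_tL^2$, so it is an energy solution by Lemma \ref{lem:force} with $\ell=1$. By Lemma \ref{lem:stab}, it equals $\Y$ on $[0,T_0]$. Since $\abs{\Y(T_0)}_\star\ge2m$, we conclude that $T_\epsilon=T'$ for small $\epsilon$, and that $\Y^\epsilon\to\Y$ in $C([0,T'];C^1)$.

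By interpolation, $\Y^\epsilon\to\Y$ in $L^2_tH^2$, so $E(\Y^\epsilon)\to E(\Y)$ in $L^1(0,T')$. These functions are monotone and agree at $t=0$, and the limit is continuous. Hence they converge uniformly on $[0,T]$. Weak convergence in $H^2$ and convergence of the energies, both uniform in $t$, give convergence in $C([0,T];H^2)$.

If $E(\Y(T))<E_0<E_8$, then $E(\X^\epsilon(t))\le E_0$ for $t\ge T/L$ and small $\epsilon$. So $\abs{\X^\epsilon}_\star$ is bounded below on $[0,T_*)$, uniformly in $\epsilon$. Theorem \ref{thm:global}(i) and Lemma \ref{lem:exp} then apply. \qed

\section{Obstructions to global existence}\label{sec:sharp}
Here we prove Theorem \ref{thm:sharp}.

\subsection{Breakdown in finite time}
We construct a curve $\Y$ whose curvature is a smooth function truncated at $1/\epsilon$. The corner in the curvature forces a large dissipation at all nearby admissible curves. On the other hand, the constraint $\abs{\X_{ss}}\le1/\epsilon$ limits how fast the energy can drop. The mechanism resembles the Beurling--Deny criterion for positivity preserving semigroups, and it rests on the failure of truncation in $H^{3/2}$.

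\emph{Step 1: the limiting curve.} Let $\bm C$ be a circle, and let $\delta$ be given by Lemma \ref{lem:wide} for $\bm C$. Choose a smooth even function $\varphi$ supported in $[-\frac14,\frac14]$, with $\varphi(0)=1$ and $\varphi'<0$ on $(0,\frac14)$. Let $\psi$ be the $\frac12$-periodic function given by
\[
\psi(s)=\frac{1}{\epsilon N}\sum_{j=1}^N\varphi(2^js),\qquad\abs{s}\le\tfrac14.
\]
The $H^{1/2}$ inner product of the $i$th and $j$th dilates is $O(2^{-\abs{i-j}/2})$. Hence $\norm{\psi}_{1/2}\to0$ as $N\to\infty$. Put
\[
b=b_0+\psi,\qquad\kappa=\min\{b,1/\epsilon\},
\]
and choose the constant $b_0\in[2\pi-\int\psi,\,2\pi]$ so that $\int_\T\kappa=2\pi$. For large $N$ we have $\kappa>0$. Truncation does not increase the Gagliardo seminorm of $H^{1/2}$, so $\norm{\kappa-2\pi}_{1/2}\to0$.

Let $\Y$ be the unit speed planar curve with curvature $\kappa$ and normal $\bm e_{\rm n}$. Its tangent turns by $\pi$ over each half period, so it is closed and convex. Fix $N$ so large that, after a rigid motion, $\norm{\Y-\bm C}_{5/2}<\eta$ and $\norm{\Y-\bm C}_{L^\infty}<\delta/2$. The function $b$ crosses the level $1/\epsilon$ with nonzero slope. Thus $\kappa_s$ has a jump, $\kappa\notin H^{3/2}$, and
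\begin{equation}\label{eq:rough}
\Y\notin H^{7/2}.
\end{equation}

\emph{Step 2: a bound on the energy drop.} Let $\X$ be inextensible and admissible, and put $\Z=\X-\Y$. Where $b>\kappa$, we have $\Y_{ss}=\bm e_{\rm n}/\epsilon$ and hence $\bm e_{\rm n}\cdot\Z_{ss}\le0$. Since $\kappa$ is Lipschitz, $b\,\bm e_{\rm n}\in H^2$. Therefore
\begin{equation}\label{eq:drop}
E(\X)-E(\Y)\ge\ip{\kappa\,\bm e_{\rm n},\Z_{ss}}\ge\ip{b\,\bm e_{\rm n},\Z_{ss}}\ge-C\norm{\X-\Y}.
\end{equation}

\emph{Step 3: smooth data.} Let $\kappa_n$ be the mollification at scale $1/n$ of $(1-\frac1n)\kappa+\frac{2\pi}{n}$. It is smooth and $\frac12$-periodic, has integral $2\pi$, and satisfies $0<\kappa_n<1/\epsilon$. The corresponding closed convex curves $\Xin_n$ converge to $\Y$ in $H^3$. By Blaschke's rolling theorem, their reach is $1/\max\kappa_n$, so they are admissible. Put $\eta_n=\norm{\Xin_n-\Y}_2>0$. We claim that $T_*(\Xin_n)\le\eta_n$ for large $n$, which proves (i).

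Suppose instead that, for infinitely many $n$, the solution $\X_n$ exists on $[0,\eta_n]$. Let $I_n=\int_0^{\eta_n}D\,dt\le E(\Xin_n)$. While $\norm{\X_n-\bm C}_{L^\infty}\le\delta$, Lemma \ref{lem:wide} gives
\begin{equation}\label{eq:move}
\norm{\X_n(t)-\Y}\le\eta_n+C(\eta_nI_n)^{1/2}\to0.
\end{equation}
By interpolation with the energy bound, $\X_n$ stays in this neighborhood on all of $[0,\eta_n]$ when $n$ is large. From \eqref{eq:drop} and \eqref{eq:move},
\[
I_n=E(\Xin_n)-E(\X_n(\eta_n))\le C\eta_n+C(\eta_nI_n)^{1/2}.
\]
Hence $I_n\le C\eta_n$, and $D(t_n)\le C$ at some $t_n\in(0,\eta_n)$. The upper bound in Lemma \ref{lem:wide} gives $\norm{\ff}_{-1/2}\le C$ at that time. By Lemma \ref{lem:force}, $\X_n(t_n)$ is bounded in $H^{7/2}$. It converges to $\Y$ by \eqref{eq:move}, which contradicts \eqref{eq:rough}. \qed

\subsection{The energy threshold}
Let $\bm\Gamma$ be the figure-eight elastica in the horizontal plane, with tension $\tau_\Gamma$. Its only double point is a transversal crossing, which we place at $\bm\Gamma(0)=\bm\Gamma(\frac12)$. Consider the linear equation
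\begin{equation}\label{eq:lin}
4\pi\zeta_t=-\zeta_{ssss}+(\tau_\Gamma\zeta_s)_s,
\end{equation}
and put $d(t)=\zeta(0,t)-\zeta(\frac12,t)$. Take smooth data equal to $s^4$ near $0$ and to $0$ near $\frac12$. Then $d(0)=0$ and $d'(0)<0$. A small perturbation gives smooth data $\zeta_0$ with $d(0)>0>d(t_1)$ for some $t_1>0$.

Rescale $\bm\Gamma+\delta\zeta_0\bm e_3$ to unit length and parameterize it by arclength. For $\delta>0$ this curve is smooth and embedded. It equals $\bm\Gamma+\delta\zeta_0\bm e_3+O(\delta^2)$ in $H^2$, so its energy is below $E_8+\eta$ for small $\delta$. Let $\Y^\delta$ be the corresponding solution of \eqref{eq:RFT}, and put $\zeta^\delta=\delta^{-1}\Y^\delta\cdot\bm e_3$. Then $\zeta^\delta$ solves \eqref{eq:lin} with the additional forcing
\[
\big((\tau^\delta-\tau_\Gamma)\zeta^\delta_s\big)_s+2\pi(\Y^\delta_t\cdot\Y^\delta_s)\zeta^\delta_s.
\]
Apply Lemma \ref{lem:stab} to $\Y^\delta$ and the stationary solution $\bm\Gamma$. It shows that $\zeta^\delta$ is bounded in $L^\infty_tH^2$ and that the forcing is $O(\delta)$ in $L^2_tL^2$. So $\zeta^\delta\to\zeta$ in $C([0,t_1];H^2)$.

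The horizontal projection of $\Y^\delta(t)$ is $C^1$ close to $\bm\Gamma$. It therefore has a crossing at parameters near $(0,\frac12)$ which depend continuously on $t$. The difference in height at this crossing is $\delta(d(t)+o(1))$, which changes sign. Fix a small $\delta$. Then $\Y^\delta$ has a first self-intersection at some $t_c\in(0,t_1)$, and $\abs{\Y^\delta(T)}_\star\to0$ as $T\uparrow t_c$. Applying Theorem \ref{thm:RFT} for each $T<t_c$ proves (ii). \qed

\subsection{Knots}
Suppose that $T_*=\infty$ and $\liminf_{t\to\infty}\rho(\X(t))>\epsilon$. By Theorem \ref{thm:local}(ii) and (R3), $\X(t)$ converges in $C^1$ through embeddings to an embedded elastica. This limit has the knot type of $\Xin$, so (E3) proves (iii). \qed

\appendix
\section{Proof of Lemma \ref{lem:limit}}\label{app:RFT}
First fix an inextensible $C^2$ embedding $\Y$, and put $\bm g=\mc R_0(\Y)\bw\in C^1$. Equivalently, $\bw=\frac1{4\pi}({\bf I}+\Y_s\otimes\Y_s)\bm g$. The line force $\bm g$ generates the Stokes flow
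\[
\bphi(\bx)=\frac1{8\pi}\int_\T\Big(\frac{\bf I}{\abs{\bm R}}+\frac{\bm R\otimes\bm R}{\abs{\bm R}^3}\Big)\bm g(s')\,ds',\qquad\bm R=\bx-\Y(s').
\]
At $\bx=\Y(s)+\bz$ with $r$ small, we have
\[
\abs{\bm R}\simeq r+\abs{s'-s},\qquad\bm R=\bz-(s'-s)\Y_s(s)+O(\abs{s'-s}^2).
\]
Dropping the quadratic error and replacing $\bm g(s')$ by $\bm g(s)$ changes the velocity by $O(1)$ and the stress by $O(\abs{\log r})$. Consequently
\[
\bphi=\abs{\log r}\,\bw(s)+O(1),\qquad\abs{\nabla\bphi}\le C/r.
\]
Moreover, the stress differs by $O(\abs{\log r})$ from that of a uniform force $\bm g(s)$ on the tangent line. By force balance, the latter stress has total traction $\bm g(s)$ around each cross section. Hence
\[
\int_0^{2\pi}(\bm\sigma[\bphi]\bm n)\mc J_\epsilon\,d\theta=\bm g(s)+O(\epsilon L).
\]

The field $\bphi'=\bphi+(2-r/\epsilon)_+(L\bw(s)-\bphi)$ has trace $L\bw$, and $\norm{\nabla(\bphi'-\bphi)}_{L^2}\le C$. Both $\bu_{\bv}$ and $\bphi$ are Stokes flows in $\Omega_{\Y}$. By \eqref{eq:form} and Proposition \ref{prop:thin},
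\[
La_{\Y}(\bv,\bw)=\int_{\Omega_{\Y}}\nabla\bu_{\bv}:\bm\sigma[\bphi]\,d\bx+O\big(a_{\Y}(\bv)^{1/2}\big)=\ip{\bv,\bm g}+O\big(a_{\Y}(\bv)^{1/2}\big).
\]
This proves the lemma for the fixed curve $\Y$, with $o(1)=C_{\Y}L^{-1/2}$.

Now let $\delta>0$ be small, and choose a finite $\delta$-net for $\bigcup_\epsilon\mc K_\epsilon$ in $C^1$ modulo translations. Compare $\X\in\mc K_\epsilon$ with the nearest curve $\Y$ of the net, using \eqref{eq:lip}, Lemma \ref{lem:pert}(a) and \eqref{eq:twosided}. Both $La(\bv,\bw)$ and $\ip{\bv,\mc R_0\bw}$ change by at most $C(\delta+\epsilon^{1/2})(La_{\X}(\bv))^{1/2}$, where $C$ does not depend on the net. Let $\epsilon\to0$ and then $\delta\to0$. \qed

\section{Proof of Lemma \ref{lem:stab}}\label{app:stab}
Put $\varsigma=\tau^1-\tau^2$ and $\mu=1+\norm{\Y^1_t}+\norm{\Y^2_t}$. The energy identity for \eqref{eq:RFT} gives $\int_0^T\mu^2\le C$. The forces $\ff^i=\mc R_0(\Y^i)\Y^i_t$ satisfy
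\[
\norm{\ff^i}\le C\mu,\qquad\norm{\ff^1-\ff^2}\le C(\norm{\Z_t}+\mu\norm{\Z_{ss}}).
\]
By Lemma \ref{lem:force} and interpolation, $\norm{\tau^i}_1\le C\mu$ and $\norm{\Y^i_{ss}}_1\le C\mu^{1/2}$. Subtracting the identities \eqref{eq:tau} for the two solutions gives
\[
\norm{\varsigma}_1+\norm{\Z_{ss}}_2\le C\big(\norm{\Z_t}+\mu\norm{\Z_{ss}}+\mu^{1/2}\norm{\Z_{ss}}_1\big).
\]
The last term is absorbed by interpolation, so $\norm{\varsigma}_1\le C(\norm{\Z_t}+\mu\norm{\Z_{ss}})$.

The difference of the two equations is
\[
\mc R_0(\Y^1)\Z_t+\Z_{ssss}=(\varsigma\Y^1_s)_s+(\tau^2\Z_s)_s-\big(\mc R_0(\Y^1)-\mc R_0(\Y^2)\big)\Y^2_t.
\]
Inextensibility gives $\ip{(\varsigma\Y^i_s)_s,\Y^i_t}=0$, and hence $\ip{(\varsigma\Y^1_s)_s,\Z_t}=-\ip{(\varsigma\Z_s)_s,\Y^2_t}$. Pairing the equation with $\Z_t$, we obtain
\[
\frac12\frac{d}{dt}\norm{\Z_{ss}}^2+2\pi\norm{\Z_t}^2\le C\mu\norm{\Z_{ss}}\big(\norm{\Z_t}+\norm{\varsigma}_1\big)\le\pi\norm{\Z_t}^2+C\mu^2\norm{\Z_{ss}}^2.
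\]
Gr\"onwall's inequality and the bound on $\varsigma$ complete the proof. \qed

\end{document}
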